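# A short proof of the coarse Baum–Connes conjecture for relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Fukaya–Oguni theorem under its original hypotheses. Those hypotheses force the peripheral subgroups to contain no expanders, in a measured sense. This property passes to the whole group by thin triangles. By convexity and Bott periodicity, it implies the coarse Baum–Connes conjecture.

## 1. Introduction

Write CBC for the statement that the coarse assembly map is an isomorphism. A *finite model* for a group $P$ is a finite (that is, cocompact) $P$-simplicial complex which is a universal space for proper actions.

**Theorem** (Fukaya–Oguni [FO]). *Let $G$ be a finitely generated group, hyperbolic relative to a finite family of infinite subgroups $P_1,\dots,P_k$. If each $P_i$ satisfies CBC and has a finite model, then $G$ satisfies CBC.*

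All groups below carry proper, left-invariant, integer-valued metrics $d$. We use a word metric on $G$ and its restriction on each $P_i$. CBC does not depend on this choice.

For a finitely supported probability measure $\nu$ on a group $\Gamma$, put
$$\sigma(\nu)^2=\sup_F\ \inf_\xi\ \sum_y\nu(y)\,\|F(y)-\xi\|^2 .$$
Here $F$ runs over the 1-Lipschitz maps from $\Gamma$ to complex Hilbert space. The infimum is attained when $\xi$ is the mean of $F$.

**Definition.** $\Gamma$ is *expander-free* if for every $r$ there is $\varepsilon>0$ such that $\sigma(\nu)\le r$ implies $\max_y\nu(y)\ge\varepsilon$.

The uniform measures on a weakly embedded sequence of expanders violate this condition. The Theorem follows at once from three implications.

**Proposition A.** *A group that has a finite model and satisfies CBC is expander-free.*

**Proposition B.** *If a finitely generated group $G$ is hyperbolic relative to expander-free subgroups $P_1,\dots,P_k$, then $G$ is expander-free.*

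**Proposition C.** *A finitely generated expander-free group satisfies CBC.*

### Earlier work

Finite asymptotic dimension, exactness and coarse embeddability in Hilbert space pass from the $P_i$ to $G$ [Os, Oz, DG]. Each implies CBC by Yu's theorem [Y2]. CBC is also known for certain non-embeddable spaces without expanders [DWY].

Deng and Toyota use controlled $K$-theory to treat relatively hyperbolic groups [DT1] and free products [DT2]. They need no finite models, but they assume stronger, twisted or quantitative, forms of CBC.

The proof in [FO] constructs a finite model for $G$ and a contractible model for the augmented space, and compares their $K$-homology with coarse $K$-homology by anti-Čech systems. It applies the Higson–Roe theorem on hyperbolic spaces without bounded geometry. It then removes the horoballs one at a time and passes to an inverse limit.

That last step [FO, Proposition 5.3] invokes a Milnor sequence for a decreasing intersection of $C^*$-algebras. No such sequence exists in general: the inclusions between the algebras $C_0(n,\infty)$ are isomorphisms on $K_1=\mathbb Z$, yet their intersection is zero. So the step needs a further argument.

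### What is new

The present proof uses none of those constructions and no controlled $K$-theory. It quotes no known case of CBC. The augmented space appears only in the elementary argument of §3. The $K$-theoretic background consists of four general facts, listed in §2, none of which concerns hyperbolicity or expanders.

To my knowledge Propositions A and C are new. Together they show that *a group with a finite model satisfies CBC if and only if it is expander-free.*

## 2. Background

Tensor products are minimal and crossed products are reduced. We write $\mathcal K$ for the compact operators. A group $\Gamma$ acts on $\ell^\infty(\Gamma,\,\cdot\,)$ by $(g\cdot a)(y)=a(yg)$, and $\lambda_g$ denotes the group unitaries in a crossed product.

**(F1)** [Y1, STY] A finitely generated group $\Gamma$ satisfies CBC if and only if its Baum–Connes assembly map with coefficients in $\ell^\infty(\Gamma,\mathcal K)$ is an isomorphism.

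**(F2)** [MN] There is a $\Gamma$-$C^*$-algebra $N$ such that the groups $O_*(A)=K_*((N\otimes A)\rtimes\Gamma)$ fit into a natural long exact sequence with the assembly map $\mu$:
$$\cdots\to O_{*+1}(A)\to K^{\rm top}_*(\Gamma;A)\xrightarrow{\ \mu\ }K_*(A\rtimes\Gamma)\to O_*(A)\to\cdots .$$
Moreover:

- $O_*$ is half-exact on extensions with an equivariant completely positive contractive section.
- $O_*(A)=0$ if $A$ is *proper*, that is, an equivariant $C_0(Z)$-algebra over a proper $\Gamma$-space $Z$.
- An equivariant homomorphism that is an isomorphism on $K_*^H$ for all finite $H\le\Gamma$ is an isomorphism on $K_*^{\rm top}$.

As usual, these statements extend to nonseparable algebras by taking direct limits over separable invariant subalgebras. We need the last one only for groups with a finite model, where it is the five lemma applied cell by cell.

**(F3)** (Higson [H1, H2]) A stable, split exact functor from $C^*$-algebras to abelian groups is homotopy invariant. On separable algebras it factors through $KK$.

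We apply (F3) to two functors of an algebra $D$, both built from bounded functions with values in $\mathcal K\otimes D$. They are split exact because splittings act pointwise. They are stable because, after identifying $\mathcal K\otimes\mathcal K$ with $\mathcal K$, the corner embedding is conjugation by a constant isometry.

**(F4)** (Lück–Oliver [LO, §2]) Every finite proper $\Gamma$-CW complex carries a $\Gamma$-vector bundle whose fibre at each point is a nonzero multiple of the regular representation of the stabilizer.

We also use an elementary estimate:
$$\nu(S),\ \nu(S')\ge\eta\quad\Longrightarrow\quad d(S,S')\le 2\sigma(\nu)/\sqrt\eta.\tag{1}$$
Indeed, each of the two sets contains a point where $d(\cdot,S)$ is within $\sigma(\nu)/\sqrt\eta$ of its mean.

## 3. Proof of Proposition B

We use the definition of relative hyperbolicity in [GM, FO]. Attach to the Cayley graph of $G$, along each coset $gP_i$, a *horoball* with vertices $(x,t)$, where $x\in gP_i$ and $t\ge0$ is an integer called the *depth*. We identify $(x,0)$ with $x$. Vertical edges join $(x,t)$ to $(x,t+1)$. Horizontal edges join $(x,t)$ to $(x',t)$ when $0<d(x,x')\le2^t$.

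The resulting graph $X$ is locally finite, and $G$ acts on it with finitely many orbits at each depth. Its metric satisfies $d_X\le d$ on $G$. Relative hyperbolicity means that $X$ is hyperbolic. So there is an integer $\delta$ such that geodesics $\gamma_y,\gamma_{y'}$ from any vertex $c$ to $y,y'$ satisfy
$$d_X(\gamma_y(t),\gamma_{y'}(t))\le\delta\qquad\text{for }0\le t\le d_X(c,y)-d_X(y,y').\tag{2}$$

Suppose that $\sigma(\nu_n)\le r$ and $\max\nu_n\to0$. We use a centre of mass, as in Gromov's treatment of expanders [Gr]. Let $c=c_n$ be a vertex of $X$ minimizing $\sum_y\nu_n(y)d_X(c,y)$. Fix geodesics $\gamma_y$ from $c$ to all $y\in G$.

$(*)$ *If $\gamma_y$ passes within $L$ of a vertex $z$ for a set of $y$ of measure at least $3/4$, then $d_X(c,z)\le4L$.*

To see this, move $c$ to $z$. The distance to those $y$ changes by at most $2L-d_X(c,z)$, and the distance to the others by at most $d_X(c,z)$. Minimality gives $0\le 2L-\frac12d_X(c,z)$.

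After passing to a subsequence, one of two cases holds.

**Case 1: the depth of $c_n$ is bounded.** Balls of any fixed radius about $c_n$ then have bounded cardinality, so their measure tends to zero. Put $t=4\delta+1$. Let $M$ bound the size of the $t$-ball, and put $\eta=1/(8M)$.

Discard the $y$ with $d_X(c,y)\le t+2r/\sqrt\eta$. Sort the others into classes by the vertex $\gamma_y(t)$, and discard the classes of measure less than $\eta$. For large $n$, measure at least $3/4$ remains. By (1) and (2), the vertices labelling any two remaining classes are within $\delta$ of each other. Applying $(*)$ to one of them gives $t\le4\delta$, a contradiction.

**Case 2: the depth of $c_n$ tends to infinity.** After translating and passing to a subsequence, $c_n$ lies in the horoball over a fixed $P=P_i$, at depth greater than $\delta+1$. Let $\operatorname{pr}(y)\in P$ be the first vertex of depth $0$ on $\gamma_y$.

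Consider the segment of $\gamma_y$ from $c$ to $\operatorname{pr}(y)$, and let $m$ be its maximal depth. Compare it with the path that goes vertically to depth $m$, makes all the same horizontal moves there, and returns vertically. Since the segment is geodesic, its depth is first nondecreasing and then nonincreasing. Also, no two successive horizontal moves both occur at depth less than $m$, since they could be merged at depth $m$. Hence, once the segment is at depth at most $\delta+1$, it ends within $\delta+2$ steps.

Let $y,y'$ be adjacent in $G$, with $\operatorname{pr}(y)=\gamma_y(s)$, $\operatorname{pr}(y')=\gamma_{y'}(s')$ and $s\le s'$. By (2), $\gamma_{y'}(s-1)$ is within $\delta$ of $\gamma_y(s-1)$, which has depth $1$. Therefore
$$d_X(\operatorname{pr}y,\operatorname{pr}y')\le2\delta+3.$$
By local finiteness and $G$-invariance, $\operatorname{pr}\colon(G,d)\to(P,d)$ is $\Lambda$-Lipschitz with $\Lambda$ independent of $n$.

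Thus $\sigma(\operatorname{pr}_*\nu_n)\le\Lambda r$. Since $P$ is expander-free, $\operatorname{pr}_*\nu_n$ has an atom $z_n$ of mass at least some fixed $\varepsilon\in(0,1/4]$. By (1), the ball of radius $L=2\Lambda r/\sqrt\varepsilon$ about $z_n$ has mass at least $3/4$. Now $(*)$ bounds the depth of $c_n$ by $4L$, a contradiction. ∎

## 4. Proof of Proposition A

Let $P$ satisfy CBC and have a finite model $E$. Then $P$ is finitely generated. Subdivide $E$ so that stabilizers fix simplices pointwise, and give it the path metric. Let $A$ be the $P$-algebra of bounded uniformly continuous functions $E\to\mathcal K$, and let $e\in A$ be a constant rank-one projection.

We first construct an integer-valued "rank" on $K_0(A\rtimes P)$, by a version of the descent principle [Ro]. We then show that expanders would produce projections of infinite rank. These are ghost projections, as in [HLS].

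**Lemma 1.** *There is a homomorphism $\tau\colon K_0(A\rtimes P)\to\mathbb Z$ with $\tau[e]\ne0$.*

*Proof.* Take a bundle $W$ over $E$ as in (F4), of rank $m$, with an invariant Hermitian metric. It is needed only to handle torsion. Let $B_n$ be the algebra of bounded continuous sections of $\operatorname{End}(W^{\otimes n})\otimes\mathcal K$. Let $A_n\subset B_n$ consist of the sections whose $P$-translates are equicontinuous on each simplex. Then $A_0=A$, and $f\mapsto f\otimes1_W$ defines maps $\iota\colon A_n\to A_{n+1}$.

We claim that $\iota^\ell$ is zero on $O_*$, where $\ell=\dim E+1$. Filter $A_n$ by the ideals of sections vanishing on the skeleta. Trivialize $W$ equivariantly over one simplex in each orbit. In these trivializations, coning off to zero at barycentres gives equivariant completely positive contractive sections for the resulting extensions. By half-exactness, it suffices to show that $\iota$ is zero on $O_*$ of each of the $\ell$ subquotients.

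A subquotient is a finite direct sum over orbits of open simplices $\Delta$. If $\Delta$ has stabilizer $H$, then $f\mapsto\big((z,g)\mapsto(gf)(z)\big)$ identifies its summand with
$$C_0(\Delta)\otimes\ell^\infty(P,C\otimes\mathcal K)^H,\qquad C=\operatorname{End}(W_\Delta^{\otimes n}).$$
The superscript $H$ means that $a(hg)=h\cdot a(g)$. Since $W_\Delta$ is a multiple of $\ell^2(H)$, the map $C\to C\otimes\operatorname{End}(W_\Delta)$ factors equivariantly through $C\otimes C(H)$. So on this summand $\iota$ factors through an iterated suspension of
$$\ell^\infty(P,C\otimes C(H)\otimes\mathcal K)^H\cong\ell^\infty(P,\mathcal K).$$
This algebra has $O_*=0$ by CBC and (F1). The claim follows.

By the claim and (F2), for $x\in K_0(A\rtimes P)$ we can write $\iota^\ell_*x=\mu(x')$. The class $x'$ is unique up to the image of $O_1(A_\ell)$. Using the claim again, $x\mapsto\iota_*^\ell x'$ is a well-defined homomorphism to $K_0^{\rm top}(P;A_{2\ell})$. Compose it with
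$$K_0^{\rm top}(P;A_{2\ell})\to K_0^{\rm top}(P;B_{2\ell})\cong K_0^{\rm top}(P;B_0)\cong K_0^{\rm top}(P;\mathbb C).$$
The first isomorphism is Morita equivalence. For the second, let $H\le P$ be finite. The space $E$ is $H$-contractible, and $D\mapsto K^H_*(C_b(E,\mathcal K\otimes D))$ is homotopy invariant by (F3). Hence $\mathcal K\to B_0$ is an isomorphism on $K_*^H$, and (F2) applies.

For any $P$-algebra $B$, the map $K_0(B)\to K_0(B\rtimes P)$ factors naturally through $\mu$. Also $W$ is trivial as a nonequivariant bundle. So our composite sends $[e]$ to $m^{2\ell}$ times the class of a point. That class has infinite order, since it assembles to $[1]\in K_0(C_r^*P)$, which has trace $1$. Finally, $K_0^{\rm top}(P;\mathbb C)=K_0^P(E)$ is finitely generated, so some homomorphism to $\mathbb Z$ is nonzero on that class. ∎

The next lemma is a quantitative version of a result of Li, Špakula and Zhang [LSZ].

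**Lemma 2.** *Let $\nu$ have finite support $Y\subset P$, and let $e_\nu$ be the projection onto $\sqrt\nu\in\ell^2(Y)$. For every integer $R\ge1$, there is a matrix $T$ with $\|T-e_\nu\|\le2\sigma(\nu)/R$ and $T_{yy'}=0$ whenever $d(y,y')>R$.*

*Proof.* By Hahn–Banach, it suffices to bound $|\omega(e_\nu)|$ for a functional $\omega$ of norm at most $1$ that kills all such band matrices. Write
$$\omega(T)=\sum T_{yy'}\langle a_{y'},b_y\rangle,\qquad \sum\|a_y\|^2\le1,\quad\sum\|b_y\|^2\le1 .$$
Then $a_{y'}\perp b_y$ whenever $d(y,y')\le R$. Moreover $\omega(e_\nu)=\langle a,b\rangle$, where $a=\sum\sqrt{\nu(y)}\,a_y$ and $b=\sum\sqrt{\nu(y)}\,b_y$ have norm at most $1$.

For $x\in P$, let $\Pi_x^i$ be the projection onto $\operatorname{span}\{a_y:d(x,y)\le i\}$. Put $F_x=\frac1R\sum_{i=1}^R\Pi^i_x$. Then $F_ya_y=a_y$ and $F_yb_y=0$. Since $\Pi_x^i\le\Pi_{x'}^{i+d(x,x')}$, telescoping gives $\|F_x-F_{x'}\|\le d(x,x')/R$.

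Put $\bar F=\sum\nu(y)F_y$. For a unit vector $\xi$, the map $x\mapsto RF_x\xi$ is 1-Lipschitz. So Cauchy–Schwarz gives
$$|\langle(1-\bar F)a,\xi\rangle|=\Big|\sum_y\sqrt{\nu(y)}\,\langle a_y,(F_y-\bar F)\xi\rangle\Big|\le\sigma(\nu)/R .$$
In the same way $\|\bar Fb\|\le\sigma(\nu)/R$. Now use $\langle a,b\rangle=\langle(1-\bar F)a,b\rangle+\langle a,\bar Fb\rangle$. ∎

*Proof of Proposition A.* Suppose that $\sigma(\nu_n)\le r$ for $n\ge0$ and $\max\nu_n\to0$. Let $Y_n$ be the support of $\nu_n$, and realize $\mathcal K$ on $\mathcal H=\bigoplus_n\ell^2(Y_n)\otimes\ell^2(\mathbb N)$. Conjugating $e_{\nu_n}$ by the diagonal unitary $(\lambda_y^{-1})_{y\in Y_n}$ gives the projection
$$q_n=\Big(\sqrt{\nu_n(y)\nu_n(y')}\;\lambda_{y^{-1}y'}\Big)_{y,y'}\in B(\ell^2Y_n)\otimes C_r^*P .$$
For any sequence $\kappa=(\kappa_n)$ of nonnegative integers, put
$$q(\kappa)=\bigoplus_nq_n\otimes1_{\kappa_n},$$
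where $1_s$ projects onto the first $s$ basis vectors of $\ell^2(\mathbb N)$. By Lemma 2, $q(\kappa)$ is within $2r/R$ of a finite sum $\sum_{d(1,g)\le R}t_g\otimes\lambda_g$ with $t_g\in B(\mathcal H)$. So it lies in $B(\mathcal H)\otimes C_r^*P$ and is a multiplier of $A\rtimes P$.

In fact $q(\kappa)\in A\rtimes P$. Fix $o\in E$. Let $\phi_n\colon E\to[0,1]$ be 1-Lipschitz, equal to $1$ on the ball $B(o,L_n)$, and zero outside $B(o,L_n+1)$. Then
$$\|\phi_nq_n\|^2=\sup_{z\in E}\sum_y\nu_n(y)\,\phi_n(y^{-1}z)^2 .$$
By properness, the number of nonzero terms is bounded in terms of $L_n$ alone. Since $\max\nu_n\to0$, we can let $L_n\to\infty$ so slowly that $\|\phi_nq_n\|\to0$.

The function $\chi=\bigoplus_n(1-\phi_n)\otimes1_{\kappa_n}$ is Lipschitz and has finite rank at each point of $E$. Thus $\chi\in A$, and $\chi q(\kappa)\in A\rtimes P$. The remainder
$$q(\kappa)-\chi q(\kappa)=\bigoplus_n\phi_nq_n\otimes1_{\kappa_n}$$
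is a norm-convergent sum of elements of $A\rtimes P$. This proves the assertion.

We finish with an argument in the style of Specker [Sp]. The integer $f(\kappa)=\tau[q(\kappa)]$ is additive in $\kappa$, because a direct sum of shifts conjugates $q(\kappa')$ to $q(\kappa+\kappa')-q(\kappa)$. On each unit sequence $f$ equals $\tau[e]$. For $\kappa_n=\epsilon_n2^n$ with $\epsilon_n\in\{0,1\}$, additivity gives
$$f(\kappa)\equiv\tau[e]\sum_{n<s}\epsilon_n2^n\pmod{2^s}\qquad\text{for all }s.$$
So $\tau[e]$ times any 2-adic integer is an ordinary integer. This is impossible, since $\tau[e]\neq0$ and there are uncountably many 2-adic integers. ∎

## 5. Proof of Proposition C

Let $\Gamma$ be expander-free. We follow the outline of Yu's argument [Y2; WY, Chapter 12]: cut into finite pieces and multiply by a slowly varying Bott element. The new point is that the inner product defining the Bott element may vary over the ambient vector space. No coarse embedding is then needed.

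**Lemma 3.** *For every $r>0$ there is $\rho$ with the following property. Let $Y\subset\Gamma$ be finite, and regard it as the standard basis of $V=\mathbb C^Y$, with Euclidean norm $|\cdot|$. There are a seminorm $\|\cdot\|$ on $V$ and a continuous family of self-adjoint matrices $M_v\ge1/r$, for $v\in V$, such that for all $y,y'\in Y$ and $v\in V$:*

- *(a) $\|y-y'\|=d(y,y')$;*
- *(b) $|M_v(y-y')|\le2d(y,y')/r$;*
- *(c) if $|M_v(v-y)|\le1$, then $\|v-y\|<\rho$.*

*Proof.* Take $\varepsilon$ for $r$ as in the Definition, and choose $\rho>0$ with $\varepsilon\rho^2>r^2$. Let $\mathcal Q$ be the set of Hermitian forms
$$Q(w)=\Big\|\sum_yw_yF(y)\Big\|^2,$$
where $F$ is a 1-Lipschitz map from $\Gamma$ to Hilbert space with $F(1)=0$. This set is convex, as one sees from $\sqrt t\,F\oplus\sqrt{1-t}\,F'$. Put $\|w\|^2=\sup_{Q\in\mathcal Q}Q(w)$. Taking $F=d(\cdot,y')-d(1,y')$ gives (a).

We claim that for each $v$ some $Q\in\mathcal Q$ satisfies
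$$\text{for every }y\in Y,\qquad \|v-y\|<\rho\quad\text{or}\quad Q(v-y)>r^2.\tag{3}$$
We use a separation argument, as in [Te]. Let $Z=\{y\in Y:\|v-y\|\ge\rho\}$. If the claim fails, the convex set $\{(Q(v-y))_{y\in Z}:Q\in\mathcal Q\}$ misses $(r^2,\infty)^Z$. Separating the two sets gives a probability measure $\nu$ on $Z$ with
$$\sum_y\nu(y)Q(v-y)\le r^2\qquad\text{for all }Q\in\mathcal Q .$$
Hence $\sigma(\nu)\le r$, so $\nu(y)\ge\varepsilon$ for some $y\in Z$. But then $\|v-y\|^2\le r^2/\varepsilon<\rho^2$, a contradiction.

Condition (3) is open in $v$ and convex in $Q$. A partition of unity therefore gives a continuous family $Q_v\in\mathcal Q$ satisfying it. Define the positive matrix $M_v$ by $|M_vw|^2=(Q_v(w)+|w|^2)/r^2$. Then (b) follows from $|y-y'|^2\le2d(y,y')^2$, and (c) follows from (3). ∎

**Step 1: reduction to finite pieces.** For $i=0,1$, let $\mathcal F_i$ be the family of sets contained in a bounded neighbourhood of
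$$\{y\in\Gamma:\lfloor\sqrt{d(1,y)}\rfloor\equiv i \bmod 2\}.$$
Each such set misses annuli of unbounded width. So for every $s$ it is a union of finite sets at mutual distances greater than $s$.

Let $\mathcal F$ be one of $\mathcal F_0$, $\mathcal F_1$, $\mathcal F_0\cap\mathcal F_1$. For a $C^*$-algebra $D$, let $I(D)\subset\ell^\infty(\Gamma,\mathcal K\otimes D)$ be the closure of the functions supported in a member of $\mathcal F$. The three choices give three ideals $(N\otimes I(\mathbb C))\rtimes\Gamma$ of $(N\otimes\ell^\infty(\Gamma,\mathcal K))\rtimes\Gamma$. The first two sum to the whole algebra. The third is their product, hence their intersection. By Mayer–Vietoris, (F1) and (F2), it suffices to prove $O_*(I(\mathbb C))=0$ for each choice.

From now on, the only property of $N$ we use is that $O_*$ vanishes on proper algebras. So we may replace $N$ by a suspension or a matrix algebra over it. It therefore suffices to treat the functor
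$$\Psi(D)=O_1(I(D)),$$
to which (F3) applies, and to show that $[u]=0$ in $\Psi(\mathbb C)$ for each invertible element
$$u=1+T,\qquad T=\sum_i(n_i\otimes a_i)\lambda_{g_i}.$$
By density we may assume that the sum is finite and that each $a_i$ is supported in a member of $\mathcal F$.

Choose $Y\in\mathcal F$ containing $y$ and $yg_i$ whenever $a_i(y)\ne0$. Partition $Y$ into finite sets $Y_1,Y_2,\dots$ so that each such pair $y,yg_i$ lies in a single $Y_j$.

**Step 2: compressing $u$.** By a *field* in $D$ we mean a function $p$ from $\Gamma$ to the projections of $D$ which vanishes off $Y$ and is $(4/r)$-Lipschitz on each $Y_j$. Regard $u$ and $p$ as elements of
$$\big(N^+\otimes\ell^\infty(\Gamma,\mathcal K^+\otimes D^+)\big)\rtimes\Gamma,$$
where $+$ denotes unitization. Then
$$\|[p,u]\|\le\frac4r\sum_i\|n_i\|\,\|a_i\|\,d(1,g_i).$$
Fix $r$ so large that the right side is less than $\|u^{-1}\|^{-1}$. Then $pup+(1-p)u(1-p)$ is invertible, and hence so is $1+pTp$. Every field thus defines a class
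$$\langle p\rangle=[1+pTp]\in\Psi(D),$$
natural under homomorphisms of $D$.

**Step 3: Bott fields.** Apply Lemma 3, with this $r$, to each $Y_j$, and put $V_j=\mathbb C^{Y_j}$. Map $V_j$ to the unit sphere of $V_j\oplus\mathbb R$ by
$$w\mapsto\big(\sin(\pi|w|)\,w/|w|,\ \cos(\pi|w|)\big)\qquad(|w|\le1),$$
sending all other points to the south pole. Compose with $x\mapsto\frac12(1+\operatorname{cl}(x))$, where $\operatorname{cl}$ is self-adjoint Clifford multiplication on the spinor space $S_j$. The result is the Bott projection $\beta_j$. It is 2-Lipschitz in every dimension, and it equals a constant $\beta_j(\infty)$ outside the unit ball.

Put $D=\bigoplus_jC(V_j\cup\{\infty\},\operatorname{End}S_j)$. For $y\in Y_j$ and $0\le t\le1$, define elements of the $j$-th summand by
$$p^t(y)(v)=\beta_j\big(M_v(v-ty)\big),\qquad p^\infty(y)(v)=\beta_j(\infty).$$
They agree for $|v|\ge r+1$, and they are fields by (b). Together the $p^t$ form a field in $C([0,1],D)$. Homotopy invariance of $\Psi$ gives
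$$\langle p^0\rangle=\langle p^1\rangle .$$
No uniformity in $t$ is required here.

**Step 4: $\langle p^1\rangle=\langle p^\infty\rangle$.** Let
$$U=\bigsqcup_j\{v\in V_j:\|v-y\|<\rho\text{ for some }y\in Y_j\},$$
and let $D_U\subset D$ be the ideal of functions vanishing off $U$. For $v\in U\cap V_j$, let $b(v)$ be the probability measure on $Y_j$ with weights proportional to $\max(0,\rho-\|v-y\|)$. By (a), $b$ maps $U$ continuously to the Rips complex $\mathcal R$ of $\Gamma$ at scale $2\rho$. This is a locally compact proper $\Gamma$-space. The formula
$$(fa)(y)(v)=f(y^{-1}b(v))\,a(y)(v)$$
defines an equivariant central action of $C_0(\mathcal R)$ on $I(D_U)$. So the ideal $J=\overline{C_0(\mathcal R)I(D_U)}$ of $I(D)$ is proper, and $O_1(J)=0$.

If $p^1(y)(v)\ne p^\infty(y)(v)$, then $\|v-y\|<\rho$ by (c). Thus $v\in U$, and $y^{-1}b(v)$ lies in the closed star of the vertex $1$, which is compact. Hence $a\otimes(p^1-p^\infty)\in J$ for every $a\in\ell^\infty(\Gamma,\mathcal K)$. Consequently $1+p^1Tp^1$ and $1+p^\infty Tp^\infty$ agree modulo $(N\otimes J)\rtimes\Gamma$. Their ratio defines a class in $O_1(J)=0$, which proves the assertion.

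**Step 5: Bott periodicity.** We now know that $\langle p^0\rangle=\langle p^\infty\rangle$, and both fields are constant on each $Y_j$. Let $p$ be the field in $c_0=\bigoplus_j\mathbb C$ that equals the $j$-th minimal projection on $Y_j$. Then $p^0=h^0\circ p$ and $p^\infty=h^\infty\circ p$ for homomorphisms $h^0,h^\infty\colon c_0\to D$. Therefore
$$(h^0_*-h^\infty_*)\langle p\rangle=0 .$$

Deforming $M_v$ linearly to the identity shows that $[p^0(y)]-[p^\infty(y)]$ is the Bott generator of the $j$-th sphere, for $y\in Y_j$. It pairs to $1$ with a $K$-homology class of that sphere. Since $KK$ turns countable direct sums in the first variable into products, these classes give $\alpha\in KK(D,\mathcal K)$ with
$$\alpha\circ([h^0]-[h^\infty])=[h],$$
where $h\colon c_0\to\mathcal K$ is the diagonal embedding. By (F3), $\langle h\circ p\rangle=0$.

The field $h\circ p$ equals the matrix unit $E_{jj}$ on $Y_j$. Let $w\in\ell^\infty(\Gamma,\mathcal K^+)$ be the permutation matrix of the transposition $(1\ j)$ on $Y_j$, and $1$ off $Y$. This unitary commutes with $T$, since it acts on a different tensor factor and is constant on each $Y_j$. Conjugating by it gives
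$$0=\langle h\circ p\rangle=[1+T\otimes E_{11}]\in\Psi(\mathcal K).$$
By stability, $[u]=0$. This proves Proposition C, and with it the Theorem. ∎
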